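\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title[Regularity at every time]{Regularity at every time for large solutions of the Boltzmann and Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a regularity estimate for renormalized solutions of the spatially inhomogeneous Boltzmann and Landau equations in three dimensions. It has the following features.

\smallskip
\noindent$\bullet$ At \emph{every} positive time the solution has an explicit modulus of continuity in $L^1$, jointly in time, position and velocity. Only bounds on the total mass, second moments and entropy are used. Vacuum and unbounded densities are allowed, and the Landau--Coulomb equation is included.

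\noindent$\bullet$ Hence the solutions of Alexandre--Villani and of Villani, which are constructed as weakly continuous curves, are strongly continuous. Their defect measures have no atoms in time.

\noindent$\bullet$ The modulus depends on the angular kernel through its symbol, and it is stable in the grazing collision limit and under removal of the cutoff. Both approximations therefore converge uniformly in time for large data, along subsequences.

\smallskip
\noindent The estimate does not show that the defect measure vanishes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We ask how much of the smoothing effect of the collision operator is felt by a solution of arbitrary size. The Boltzmann equation is
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad (t,x,v)\in(0,T)\times\Omega\times\R^3,
\end{equation}
where $\Omega=\T^3$ or $\R^3$ and
\[
Q(f,f)=\int_{\R^3}\int_{\Sp^2}B(z,\sigma)(f'f'_*-ff_*)\,d\sigma dv_*,\qquad z=v-v_* .
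\]
As usual $f_*,f',f'_*$ are the values of $f$ at $v_*$, at $v'=\frac{v+v_*}2+\frac{|z|}2\sigma$ and at $v'_*=\frac{v+v_*}2-\frac{|z|}2\sigma$. We put $\cos\theta=z\cdot\sigma/|z|$. Our assumptions involve a constant $\Lambda\ge1$.

\smallskip
{\bf (A1).} $B=|z|^\gamma b(\cos\theta)$, where $-3<\gamma\le2$, $b\ge0$, and $b$ vanishes for $\theta>\pi/2$.

\smallskip
{\bf (A2).} The \emph{symbol}
\[
m(K)=\int_{\Sp^2}b(\cos\theta)\min\{1,K^2\theta^2\}\,d\sigma,\qquad K\ge1,
\]
satisfies $\Lambda^{-1}\le m(1)\le\Lambda$.

\smallskip
{\bf (A3).} $m(\lambda K)\le\Lambda\lambda^{2-\gamma}m(K)$ for all $\lambda,K\ge1$.

\smallskip
The symbol is continuous and nondecreasing, and it always satisfies
\begin{equation}\label{doubling}
m(\lambda K)\le\lambda^2m(K)\qquad(\lambda,K\ge1).
\end{equation}
So (A3) is automatic for $\gamma\le0$.

\begin{rmk}\label{examples}
Let $0<s<1$ and $0<\theta_0\le1$. The following kernels satisfy the assumptions, with $\Lambda$ independent of $\theta_0$.
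\begin{enumerate}
\item Long-range kernels: $b\sim\theta^{-2-2s}$ and $\gamma+2s\le2$. Then $m(K)\sim K^{2s}$. All inverse power laws with $\gamma>-3$ are of this type.
\item Their cutoff versions $b\mathbf 1_{\theta\ge\theta_0}$. Then $m(K)\sim\min\{K,1/\theta_0\}^{2s}$.
\item Grazing kernels: $b\sim\theta_0^{2s-2}\theta^{-2-2s}\mathbf 1_{\theta\le\theta_0}$ and $\gamma\le0$. Then $m(K)\sim\min\{K^2,\theta_0^{2s-2}K^{2s}\}\ge K^{2s}$.
\end{enumerate}
In these cases $m$ is comparable to the square of the symbol $W$ in \cite[Section 3]{He}.
\end{rmk}

The Landau equation is \eqref{eq} with $Q$ replaced by
\[
Q_L(f,f)=\nabla_v\cdot\big(\bar a\nabla_vf-(\nabla_v\cdot\bar a)f\big),\qquad
\bar a=a*_vf,\qquad a(z)=|z|^{\gamma}\big(|z|^2I-z\otimes z\big).
\]
For this equation we assume $-3\le\gamma\le0$, and we set $m(K)=K^2$ and $\Lambda=1$. The Coulomb case is $\gamma=-3$.

\subsection{Motivation and short review of the problem}
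Without cutoff the collision operator acts like a fractional diffusion \cite{ADVW}. He \cite{He} obtained its sharp upper and lower bounds by a method that survives the grazing limit. His motivation was the Cauchy problem for the original equation, together with the two limits $\theta_0\to0$ in Remark \ref{examples}. Near a Maxwellian the grazing limit has since been justified for smooth solutions \cite{DHYZ,HZ}. For spatially homogeneous solutions, the monotonicity of the Fisher information gives global regularity \cite{GS,ISV}.

Much less is known for large inhomogeneous solutions. They are smooth, in a range of parameters, under pointwise bounds on the hydrodynamic fields \cite{IS}. For the Landau equation with very hard potentials they can blow up \cite{BCGJVY}. The unconditional theory is that of renormalized solutions.

With cutoff, these solutions are strongly continuous in time, because their renormalized equation has an integrable right-hand side \cite{DL}. On the other hand, oscillations of the data persist \cite{Lions1}. For long-range interactions the situation is reversed. Lions \cite{Lions2} and Alexandre--Villani \cite{AV1} showed that oscillations disappear, in norms that are integrated in time. But the solutions of Villani \cite{Vi} and of \cite{AV1} satisfy the renormalized equation only up to a nonnegative defect measure, and they are obtained as weakly continuous functions of time. The Landau approximation of \cite{AV2} also converges strongly only after integration in time. Luo and Nie \cite{LN} have announced the removal of the defect measure for inverse power laws with $0\le\gamma\le1$. Their theorem again asserts weak continuity in time, and it excludes soft potentials. We do not use it.

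To our knowledge, the following questions were left open.
\begin{enumerate}
\item Is a large solution regular in any quantitative sense at a prescribed time?
\item Can oscillations build up and then be dissipated in a single instant, so that the defect measure has an atom in time?
\item Do the cutoff and Landau approximations converge at every time?
\end{enumerate}
The usual hypoelliptic estimates do not answer them. The diffusion coefficient is proportional to the local density, which is only integrable and may vanish.

\subsection{Notations and main results}
For $q\ge1$ let $\beta_q(f)=qf/(q+f)$ and $u=\beta_q(f)$. Following \cite{AV1}, we write $\beta_q'(f)Q(f,f)=\cR_1+\cR_2+\cR_3$, where
\begin{align*}
\cR_1&=\big(f\beta_q'(f)-u\big)\,S*_vf,\\
\int\cR_2\varphi\,dv&=\iint f_*u\Big(\int_{\Sp^2}B(\varphi'-\varphi)\,d\sigma\Big)dv_*dv,\\
\cR_3&=\iint Bf'_*\,\frac{q^2(f'-f)^2}{(q+f)^2(q+f')}\,d\sigma dv_* .
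\end{align*}
By the cancellation lemma \cite{ADVW,AV1}, $S=c|z|^\gamma$ with $0\le c\lesssim m(1)$. The same formulas apply to the Boltzmann kernel with $\gamma=-3$, and then $S=c\,\delta_0$ with $0\le c\lesssim m(1)$. For the Landau equation,
\begin{gather*}
\cR_1=\big(u-f\beta_q'(f)\big)\,\partial_i\partial_j\bar a_{ij},\qquad
\cR_3=2q^{-2}(q+f)\,\bar a\nabla_vu\cdot\nabla_vu,\\
\int\cR_2\varphi\,dv=\int u\big(\bar a:\nabla_v^2\varphi+2(\nabla_v\cdot\bar a)\cdot\nabla_v\varphi\big)dv .
\end{gather*}
Here $\cR_3=-\beta_q''(f)\bar a\nabla_vf\cdot\nabla_vf$, and it is understood that $u(t,x,\cdot)\in H^1_{\rm loc}$ for almost every $(t,x)$.

\begin{defi}\label{def}
A function $0\le f\in C([0,T];\mathcal D'(\Omega\times\R^3))$ is a \emph{renormalized solution with bound $H$} if its total mass is constant,
\begin{equation}\label{H}
\sup_{0\le t\le T}\iint f\big(1+|x|^2+|v|^2+|\log f|\big)\,dxdv\le H,
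\end{equation}
and for every $q\ge1$ one has $\cR_3\in L^1_{\rm loc}$ and
\begin{equation}\label{ren}
\partial_tu+v\cdot\nabla_xu=\cR_1+\cR_2+\cR_3+\mu_q
\end{equation}
in the sense of distributions, where $\mu_q\ge0$ is a measure. On the torus the term $|x|^2$ is omitted.
\end{defi}

This class contains the global solutions constructed in \cite{Vi,AV1} and the classical conservative solutions satisfying \eqref{H}. By \eqref{H} its elements are weakly continuous in $L^1$.

We write $\|\cdot\|$ for the norm of $L^1(\Omega\times\R^3)$ and $\cH(f)=\iint f\log f$. An integral without indicated variables is taken in $(x,v)$. Constants in $\lesssim$ depend only on $\gamma$, $\Lambda$ and $H$.

Our main result is the following a priori estimate.

\begin{thm}\label{main}
Let $f$ be a renormalized solution with bound $H$, either of the Boltzmann equation under {\rm(A1)--(A3)} or of the Landau equation with $-3\le\gamma\le0$. Let $0<r\le1$, and suppose that $M:=m(r^{-1/4})\ge e^e$. Then, whenever
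\[
M^{-1/2}\le t_1\le t_2\le T,\qquad t_2-t_1\le r,\qquad |y|\le r,\qquad |h|\le r,
\]
we have
\begin{equation}\label{modulus}
\iint\big|f(t_2,x+y,v+h)-f(t_1,x,v)\big|\,dxdv\le\frac{C(\gamma,\Lambda,H)}{(\log\log M)^{1/5}} .
\end{equation}
\end{thm}

\begin{rmk}
For long-range kernels, grazing kernels and the Landau operator, the right-hand side is $O((\log\log\frac1r)^{-1/5})$, uniformly in $\theta_0$. With a fixed cutoff $M$ stays bounded, in agreement with \cite{Lions1}. On the torus the conservation laws and the entropy inequality give a value of $H$ that is independent of $T$. The modulus is then uniform for large times.
\end{rmk}

The first consequence concerns a single solution.

\begin{thm}\label{cont}
In Theorem \ref{main} suppose that $m$ is unbounded, that is, the kernel has no cutoff or the equation is the Landau equation. Then $f\in C((0,T];L^1)$, and
\[
\mu_q(\{t\}\times\Omega\times\R^3)=0\qquad\text{for all }q\ge1,\ 0<t<T .
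\]
If also $\cH(f(t))\le\cH(f(0))$ for all $t$, then $f\in C([0,T];L^1)$.
\end{thm}

Next we consider families of kernels.

\begin{thm}\label{comp}
Let $f^n$ be solutions as in Theorem \ref{main}, with the same $\gamma,\Lambda,H$ and with symbols $m_n$ such that
\[
\lim_{K\to\infty}\liminf_{n\to\infty}m_n(K)=\infty .
\]
Then there are a subsequence and $f\in C((0,T];L^1)$ such that
\begin{equation}\label{unif}
\sup_{t_0\le t\le T}\|f^n(t)-f(t)\|\to0\qquad\text{for every }t_0>0 .
\end{equation}
Suppose in addition that
\begin{equation}\label{init}
f^n(0)\rightharpoonup f_0\ \text{in }L^1,\qquad \cH(f^n(0))\to\cH(f_0),\qquad \cH(f^n(t))\le\cH(f^n(0)).
\end{equation}
Then \eqref{unif} holds with $t_0=0$ and $f(0)=f_0$.
\end{thm}

This covers both limits $\theta_0\to0$ in Remark \ref{examples}; the limit equations are identified in \cite{AV1,AV2}. For a fixed non-cutoff kernel it says that, for each $t>0$, the values $f(t)$ of all solutions with bound $H$ form a relatively compact subset of $L^1$.

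Finally we treat the Landau approximation for the Coulomb potential.

\begin{thm}\label{coul}
Let $f^n$ be renormalized solutions with bound $H$ for Boltzmann kernels $|z|^{-3}b_n(\cos\theta)$, with $b_n\geq0$ supported in $\theta\le\pi/2$ and satisfying {\rm(A2)} uniformly. Suppose that $f^n$ converges in $L^1((0,T)\times\Omega\times\R^3)$ to a renormalized solution $f$ of the Landau--Coulomb equation. Then \eqref{unif} holds. Under \eqref{init} it holds with $t_0=0$.
\end{thm}

The convergence assumed here is the one that \cite{AV2} provides, along a subsequence, in the grazing limit.

\subsection{The new strategy: choice of a scale and comparison with free transport}
The total dissipation is finite, but it might concentrate just before the time $t_1$ that we are given. We deal with this in two steps.

\subsubsection{Choice of a scale}
Among $n$ dyadic intervals $(t_1-2\tau,t_1-\tau)$, one carries at most the fraction $1/n$ of the dissipation. On that interval the solution is nearly constant at the velocity scale $\delta$ defined by $\tau m(1/\delta)=1/K$, provided $n\gg K$. Velocity averaging then gives a matching scale in $x$. So at some time $s$ in the interval, $f(s)$ is close to a smooth profile.

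\subsubsection{Comparison with free transport}
The collision rate is unbounded, but its integral in $x$ is controlled at each time by the conservation laws. If $K$ is large, collisions barely affect test functions of scale $\delta$ between $s$ and $t_1+\tau$. The dissipation in this later interval need not be small. However, it has a sign, and a relative entropy argument turns weak closeness to the transported profile into strong closeness.

\smallskip
The tools are classical: the coercivity argument of \cite{ADVW}, velocity averaging \cite{GLPS} combined with Duhamel's formula as in \cite{Bo,GSR}, the pigeonhole principle over scales, and the relative entropy method \cite{Da}. The use of the symbol to treat all kernels at once follows \cite{He}. What is new is their combination at a time scale selected by the solution.

\subsection{Organization of the paper}
Section 2 contains upper and lower bounds for the renormalized operators. Theorems \ref{main} and \ref{cont} are proved in Section 3, and Theorems \ref{comp} and \ref{coul} in Section 4. Section 5 collects two Fourier estimates and a lemma on the initial time. Section 6 lists what remains open.

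\section{Upper and lower bounds for the renormalized collision operators}
Throughout, $\eps>0$ is small and
\[
R=\eps^{-1/2},\qquad k=e^{1/\eps}.
\]
Thus every fixed power of $R$ is $\lesssim k$. Fix $\chi_0\in C_c^\infty(B_2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_1$. Given $t_1\in[0,T]$, put
\[
\chi(t,x,v)=\chi_0\Big(\frac vR\Big)\chi_0\Big(\frac{x-(t-t_1)v}R\Big),\qquad w=\chi\,\beta_k(f),\qquad |t-t_1|\le\tfrac12 .
\]
On the torus the second factor of $\chi$, and all conditions on $|x|$ below, are omitted. The function $\chi$ solves the free transport equation and has bounded $v$-derivatives. It is supported in $\{|v|\le2R,\ |x|\le3R\}$ and equals $1$ on $\{|v|\le R,\ |x|\le R/2\}$.

We have $0\le w\le\min\{k,f\}$. Since $f-\beta_k(f)\le k^{-1/2}f+f\mathbf 1_{f>\sqrt k}$, the bound \eqref{H} gives
\begin{equation}\label{fw}
\|f(t)-w(t)\|\lesssim\eps .
\end{equation}
For $L\ge1$ we call a function $\varphi$ \emph{$L$-regular} if $|\nabla_v^j\varphi|\le L^j$ for $j=0,1,2$.

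\subsection{Upper bound}
\begin{lem}\label{upper}
Let $1\le q\le k$, and let $\varphi(x,v)$ be $L$-regular and supported in $|v|\le2R$. Then for almost every $t$
\[
\Big|\int(\cR_1+\cR_2)\varphi\Big|\lesssim k^2m(L).
\]
For the Boltzmann kernel with $\gamma=-3$ the same holds with $L^2$ in place of $m(L)$.
\end{lem}

\begin{proof}
We have $|f\beta_q'(f)-u|\le q$, and the mass of $|S|(\cdot-v_*)$ on $B_{2R}$ is $\lesssim R^5\langle v_*\rangle^2$. So the term $\cR_1$ contributes $\lesssim qR^5$.

For the Landau operator, $|a|$, $|\nabla\cdot a|$ and $|\partial_i\partial_ja_{ij}|$ obey the same bound as $|S|$. At $\gamma=-3$ the last of these is a Dirac mass. The lemma follows in this case.

For the Boltzmann operator, since $u\le q$, it suffices to show
\begin{equation}\label{Tphi}
\int_{\R^3}\Big|\int_{\Sp^2}B(\varphi'-\varphi)\,d\sigma\Big|dv\lesssim R^5\langle v_*\rangle^2m(L).
\end{equation}

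{\it Case 1: $|v|\le3R$.} We have $|v'-v|=|z|\sin(\theta/2)$, and the average of $v'-v$ over the azimuthal angle is $-z\sin^2(\theta/2)$. By Taylor's formula, the azimuthal average of $\varphi'-\varphi$ is bounded by
\[
C\min\{1,(L|z|+L^2|z|^2)\theta^2\}.
\]
Hence, by (A3), the inner integral in \eqref{Tphi} is
\[
\lesssim|z|^\gamma m(L\langle z\rangle)\lesssim\big(|z|^\gamma\mathbf 1_{|z|\le1}+\langle z\rangle^2\big)m(L).
\]
We integrate this over $B_{3R}$. If $\gamma=-3$, we bound the inner integral by $C|z|^{-3}(L|z|+L^2|z|^2)$ instead, which is locally integrable.

{\it Case 2: $|v|>3R$.} Now $\varphi=0$, and $\varphi'\ne0$ forces $|v'-v|\ge1$. Thus $|z|\ge1$ and $\theta|z|\ge1$. We use the change of variables of the cancellation lemma \cite{ADVW}: for $F\ge0$,
\[
\iint bF(v',|z|,\theta)\,d\sigma dv
=\iint\frac{b}{\cos^3(\theta/2)}\,F\Big(v,\frac{|z|}{\cos(\theta/2)},\theta\Big)d\sigma dv .
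\]
Since $\mathbf 1_{\theta|z|\ge1}\le\min\{1,\theta^2|z|^2\}$, the contribution of this case is
\[
\lesssim\int_{B_{2R}}\langle z\rangle^\gamma m(2\langle z\rangle)\,dv\lesssim R^5\langle v_*\rangle^2 .\qedhere
\]
\end{proof}

\subsection{Lower bound}
The next estimate needs no lower bound on the density. Where $w$ has very little mass, there is nothing to prove.

\begin{lem}\label{lower}
Let $q=k$ and $e(t,x)=\int\chi\cR_3\,dv$. There is an absolute constant $p$ such that, for almost every $(t,x)$ and all $|h|\le\delta\le1$,
\[
\int|w(v+h)-w(v)|\,dv\lesssim\frac1k+k^p\Big(\frac{1+e}{m(1/\delta)}\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
We may assume $\int w\,dv\ge1/k$. In this proof the exponents $C$ are absolute constants.

{\it Step 1: The Landau operator.} For a unit vector $\omega$ we have $a(z)\omega\cdot\omega=|z|^\gamma|z\times\omega|^2$. Let $v\in B_{2R}$. The set of $v_*\in B_{2R}$ with $|z\times\omega|\le\rho$ has volume $\lesssim R\rho^2$. If $\rho=ck^{-1}R^{-1/2}$ with $c$ small, this set carries at most half of the mass of $w$. As $w\le f$, we get $\bar a\gtrsim k^{-C}I$ on $B_{2R}$. Also $\cR_3\ge2k^{-1}\bar a\nabla_vu\cdot\nabla_vu$. Hence $\int|\nabla_vw|^2dv\lesssim k^C(1+e)$, which gives the claim.

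{\it Step 2: Localization of the Boltzmann operator.} Since
\[
u'-u=\frac{k^2(f'-f)}{(k+f)(k+f')},
\]
exchanging pre- and post-collisional velocities gives
\begin{equation}\label{e}
\iiint Bf_*\chi'(u'-u)^2\,d\sigma dv_*dv\le ke .
\end{equation}
Choose $\rho$ with $k|B_{2\rho}|=1/(2k)$. With a partition of unity write $\chi=\sum_i\chi_i$. There are $\lesssim k^C$ terms, $0\le\chi_i\le\chi$, the function $\chi_i$ is supported in a ball $B_\rho(v_i)$, and $|\nabla_v\chi_i|\lesssim1/\rho$. Put
\[
F_i=\chi_iu,\qquad g_i=w\mathbf 1_{|v-v_i|\ge2\rho}.
\]
Then $g_i\le f$ and $\int g_i\,dv\ge1/(2k)$. We write
\[
F_i'-F_i=\chi_i'(u'-u)+u(\chi_i'-\chi_i).
\]
Recall that $|v'-v_*|=|z|\cos(\theta/2)$. If $\chi_i'\ne0$ and $g_i(v_*)\ne0$, then $\rho\le|z|\le6R$, so $|z|^\gamma\gtrsim k^{-C}$. The first term is therefore controlled by \eqref{e}. If the second term and $g_i(v_*)$ are nonzero, then $|z|\le6R$ and $|\chi_i'-\chi_i|\lesssim R\theta/\rho$. Altogether,
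\[
\iiint b\,g_i(v_*)(F_i'-F_i)^2\,d\sigma dv_*dv\lesssim k^C(1+e).
\]

{\it Step 3: Conclusion.} By Lemma \ref{fourier} and the trivial bound on $\|F_i\|_{L^2}$,
\[
\int m(\max\{1,|\xi|\})\,|\hat F_i(\xi)|^2d\xi\lesssim k^C(1+e).
\]
By \eqref{doubling} and the monotonicity of $m$,
\[
\min\{1,\delta^2|\xi|^2\}\le\frac{m(\max\{1,|\xi|\})}{m(1/\delta)} .
\]
So $\|F_i(\cdot+h)-F_i\|_{L^2}^2\lesssim k^C(1+e)/m(1/\delta)$. We apply the Cauchy--Schwarz inequality and sum over $i$.
\end{proof}

\subsection{Estimates along free transport}
Let $\nu$ be the time marginal of the nonnegative measure $\chi(\cR_3+\mu_q)$ for $q=k$. Call a time \emph{regular} if, for $q=k$ and for all $q=2^j\le k$, it is a Lebesgue point of $t\mapsto\beta_q(f(t))\in L^1$ and its time slice is not charged by $\mu_q$. Almost every time is regular.

\begin{lem}\label{transport}
Let $s<t$ be regular times within distance $\frac12$ of $t_1$. Let $\psi$ be a smooth solution of the free transport equation which is $L$-regular on $[s,t]$. Then
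\begin{align}
\Big|\int w(t)\psi(t)-\int w(s)\psi(s)\Big|&\lesssim\nu((s,t))+k^2(t-s)m(L),\label{ta}\\
\nu((s,t))&\lesssim\eps+k^2(t-s).\label{tb}
\end{align}
Moreover, for $q=2^j\le k$,
\begin{equation}\label{tc}
\int\chi(t)\beta_q(f(t))\ge\int\chi(s)\beta_q(f(s))-Ck^2(t-s).
\end{equation}
For the Boltzmann kernel with $\gamma=-3$, replace $m(L)$ by $L^2$.
\end{lem}

\begin{proof}
Test \eqref{ren} with $\chi\psi$ on $(s,t)$ and use Lemma \ref{upper}. This gives \eqref{ta}. Taking $\psi=1$ and using $\cR_3+\mu_q\ge0$ gives \eqref{tc}, and also
\[
\nu((s,t))\le\int w(t)-\int w(s)+Ck^2(t-s).
\]
By \eqref{fw} and conservation of mass, the difference of the two integrals is $\lesssim\eps$.
\end{proof}

By inner approximation, \eqref{tb} holds for all open intervals in the same range.

\section{The modulus of continuity}
\subsection{Comparison with a transported profile}
\begin{prop}\label{stab}
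Let $s$ be a regular time and $s<\bar t\le\min\{s+\frac12,T\}$. Let $G\ge0$ be a smooth solution of the free transport equation with $\int G\le\int f$. Suppose that $|\nabla_v^jG|\le L^j$ on $[s,\bar t]$ for $j=1,2$ and some $L\ge1$, and that
\[
\|f(s)-G(s)\|\lesssim\eps,\qquad k^2(\bar t-s)m(L)\lesssim\eps .
\]
Then $\|f(t)-G(t)\|\lesssim\eps^{1/5}$ for every $t\in[s,\bar t]$. For the Boltzmann kernel with $\gamma=-3$, replace $m(L)$ by $L^2$.
\end{prop}

\begin{proof}
The function $f-G$ is weakly continuous in $L^1$, and the norm is weakly lower semicontinuous. So we may assume that $t$ is regular. We use the cutoff $\chi$ with $t_1=s$.

{\it Step 1: Relative entropy.} For $q=2^j\le k$ put
\[
D_q=\beta_q(G)+\beta_q'(G)(f-G)-\beta_q(f)=\frac{q^2(f-G)^2}{(q+G)^2(q+f)} .
\]
Since $0\le\beta_q'\le1$, we have $D_q\le|f-G|$. Thus $\int\chi D_q\lesssim\eps$ at time $s$. Next,
\[
\int\chi D_q=\int\chi\big(\beta_q(G)-\beta_q'(G)G\big)+\int\chi\beta_q'(G)f-\int\chi\beta_q(f).
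\]
The first integral is constant in time, because $\chi$ and $G$ are freely transported. The function $\psi=\beta_q'(G)$ is also freely transported, and it is $L$-regular up to an absolute factor. By \eqref{fw}, \eqref{ta} and \eqref{tb}, the second integral changes by $O(\eps)$. By \eqref{tc}, the third integral decreases by at most $O(\eps)$. Therefore
\begin{equation}\label{Dq}
\int\chi(t)D_q(t)\lesssim\eps\qquad\text{for all }q=2^j\le k .
\end{equation}

{\it Step 2: The $L^1$ distance.} Since $\int G\le\int f$, we have $\|f-G\|\le2\int(f-G)_+$. Let $R_1=\eps^{-1/10}$ and $J=\lceil\eps^{-1/2}\rceil$, so that $R_1\le R/2$ and $2^J\le k$. By \eqref{H}, the region where $|x|>R_1$, $|v|>R_1$ or $f>2^J$ contributes $\lesssim R_1^{-2}+J^{-1}\lesssim\eps^{1/5}$.

Split the rest of $\{f>G\}$ into the set $E_0$ where $f\le1$ and the sets $E_j$ where $2^{j-1}<f\le2^j$, for $1\le j\le J$. On $E_j$ we have $\chi=1$ and $(f-G)^2\le8\cdot2^jD_{2^j}$. So \eqref{Dq} gives
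\[
\int_{E_j}(f-G)\lesssim\big(\eps\,2^j|E_j|\big)^{1/2}.
\]
Finally $|E_0|\lesssim R_1^6$ and $\sum_{j\ge1}2^j|E_j|\le2H$. The sum over $j$ is thus $\lesssim\eps^{1/2}(R_1^3+J^{1/2})\lesssim\eps^{1/5}$.
\end{proof}

\subsection{A time at which the solution is close to a smooth profile}
Let $r$, $M$ and $t_1$ be as in Theorem \ref{main}. The left-hand side of \eqref{modulus} is at most $2H$, so we may assume that $M$ is large. With $p$ from Lemma \ref{lower}, define
\begin{equation}\label{par}
\eps=\frac{2p+61}{\log\log M},\qquad \kappa=k^{24},\qquad K=k^5\kappa^2,\qquad n=\lceil k^{2p+60}\rceil .
\end{equation}
Then $\log M=k^{2p+61}$, and so $2^n\le M^{1/2}$. Let $\eta\in C_c^\infty(B_1)$ be nonnegative with integral $1$, and let $\eta_\delta=\delta^{-3}\eta(\cdot/\delta)$.

\begin{prop}\label{good}
There are $\tau\le M^{-1/2}/K$, $\delta\in[r^{1/4},1]$ and a regular time $s\in(t_1-2\tau,t_1-\tau)$ such that, with $\ell=\delta\tau/\kappa$,
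\[
\tau\,m(1/\delta)=\frac1K,\qquad \big\|f(s)-\eta_\ell*_x\eta_\delta*_vw(s)\big\|\lesssim\eps .
\]
\end{prop}

\begin{proof}
{\it Step 1: Choice of the scale.} Let $\tau_j=2^{-j}M^{-1/2}/K$ for $1\le j\le n$. Note that $3\tau_j<t_1$. By \eqref{tb},
\begin{equation}\label{nu1}
\nu((t_1-3\tau_1,t_1))\lesssim1 .
\end{equation}
The intervals $(t_1-2\tau_j,t_1-\tau_j)$ are disjoint. So one of them, say $I=(t_1-2\tau,t_1-\tau)$ with $\tau=\tau_j$, satisfies $\nu(I)\lesssim1/n$. Moreover
\[
m(1)\le\frac1{K\tau}=2^jM^{1/2}\le M=m(r^{-1/4}).
\]
By continuity of $m$ there is $\delta\in[r^{1/4},1]$ with $\tau m(1/\delta)=1/K$.

{\it Step 2: Regularity in velocity.} Put $w_\delta=\eta_\delta*_vw$. We integrate Lemma \ref{lower} over $I$ and over the $x$-support of $w$, whose volume is $\lesssim R^3$. Since $\int_I\int e\,dxdt\le\nu(I)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{vreg}
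\frac1\tau\int_I\|w-w_\delta\|\,dt
\lesssim\frac{R^3}k+k^{p+1}\big(K\tau+K\nu(I)\big)^{1/2}
\lesssim\eps+k^{p+1}\Big(\frac Kn\Big)^{1/2}\lesssim\eps .
\end{equation}
We used $K\tau\le M^{-1/2}\le1/n$.

{\it Step 3: Regularity in position.} For $i\ge0$ set
\[
\kappa_i=2^i\kappa,\qquad \ell_i=\frac{\delta\tau}{\kappa_i},\qquad \tau^{(i)}=\tau\kappa_i^{-3/4},\qquad \zeta_i=\eta_{\ell_i/2}-\eta_{\ell_i}.
\]
Then $w_\delta-\eta_\ell*_xw_\delta=\sum_{i\ge0}\zeta_i*_xw_\delta$ in $L^1$. For $t\in I$ write $w=A_i+(w-A_i)$, where
\[
A_i(t,x,v)=\frac1{\tau^{(i)}}\int_0^{\tau^{(i)}}w(t-\varsigma,x-\varsigma v,v)\,d\varsigma .
\]
Only the values of $w$ on $I^+=(t_1-3\tau,t_1-\tau)$ occur, and $\|w\|^2_{L^2(I^+\times\Omega\times\R^3)}\lesssim k\tau$. We apply Lemma \ref{average} to $w\mathbf 1_{I^+}$, noting that $\ell_i/(\tau^{(i)}\delta)=\kappa_i^{-1/4}$. The supports in $(x,v)$ have volume $\lesssim R^6$. Hence
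\begin{equation}\label{Ai}
\frac1\tau\int_I\|\zeta_i*_x\eta_\delta*_vA_i\|\,dt\lesssim R^3k^{1/2}\kappa_i^{-1/8}\lesssim k\kappa_i^{-1/8}.
\end{equation}

We estimate the other part by duality. Let $|\phi(x,v)|\le1$, and let $\Psi$ be the convolution of $\phi$ with the reflections of $\zeta_i$ and $\eta_\delta$. Then
\[
|\nabla_x^\alpha\nabla_v^{\alpha'}\Psi|\lesssim\ell_i^{-|\alpha|}\delta^{-|\alpha'|}.
\]
The function $\psi(t',x,v)=\Psi(x+(t-t')v,v)$ solves the free transport equation in $t'$. For $0\le t-t'\le\tau^{(i)}$ it is $L_i$-regular up to an absolute factor, with
\[
L_i=\frac1\delta+\frac{\tau^{(i)}}{\ell_i}\le\frac{2\kappa_i^{1/4}}\delta .
\]
Apply \eqref{ta} between the times $t-\varsigma$ and $t$, average in $\varsigma$, and take the supremum over $\phi$. For almost every $t\in I$ this gives
\[
\|\zeta_i*_x\eta_\delta*_v(w-A_i)(t)\|\lesssim\nu((t-\tau^{(i)},t))+k^2\tau^{(i)}m(L_i).
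\]
By \eqref{nu1} and Fubini's theorem, the mean of the first term over $I$ is $\lesssim\tau^{(i)}/\tau=\kappa_i^{-3/4}$. By \eqref{doubling}, the second term is
\[
\lesssim k^2\kappa_i^{-1/4}\,\tau m(1/\delta)\le k^2\kappa_i^{-1/4}.
\]
Adding \eqref{Ai} and summing over $i$, we find
\begin{equation}\label{xreg}
\frac1\tau\int_I\|w_\delta-\eta_\ell*_xw_\delta\|\,dt\lesssim k^2\kappa^{-1/8}=\frac1k\le\eps .
\end{equation}
By \eqref{fw}, \eqref{vreg} and \eqref{xreg}, the required bound holds on average over $I$. So it holds at some regular time $s\in I$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Take $\tau,\delta,\ell,s$ from Proposition \ref{good}, and let
\[
G(t,x,v)=\big(\eta_\ell*_x\eta_\delta*_vw(s)\big)(x-(t-s)v,v),\qquad \bar t=\min\{t_1+\tau,T\}.
\]
Then $G\ge0$, $\int G\le\int f$ and $\bar t-s\le3\tau$. Since $w\le k$ and $\tau/\ell=\kappa/\delta$, we have $|\nabla_v^jG|\lesssim k(\kappa/\delta)^j$ on $[s,\bar t]$ for $j=1,2$. So we may take $L=Ck\kappa/\delta$ in Proposition \ref{stab}. By \eqref{doubling} and \eqref{par},
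\[
k^2(\bar t-s)m(L)\lesssim k^4\kappa^2\,\tau m(1/\delta)=\frac1k\le\eps .
\]
Proposition \ref{stab} now gives
\begin{equation}\label{fG}
\|f(t)-G(t)\|\lesssim\eps^{1/5}\qquad\text{for all }t\in[s,\bar t].
\end{equation}

It remains to compare $r$ with the scales of $G$. From $m(\lambda)\le\Lambda\lambda^2$ and $\delta\ge r^{1/4}$ we get
\[
r^{1/2}\le\frac\Lambda M,\qquad \tau\ge\frac{r^{1/2}}{\Lambda K},\qquad \ell\ge\frac{r^{3/4}}{\Lambda K\kappa}.
\]
Since $\log M=k^{2p+61}$, the number $M$ exceeds any fixed power of $k$ when $M$ is large. In particular $r\le\tau$, so \eqref{fG} applies at both $t_1$ and $t_2$.

The function $G$ is supported in $|v|\le3R$. Hence its first derivatives in $t$, $x$ and $v$ have $L^1$ norm $\lesssim R/\ell$ on $[s,\bar t]$. Therefore
\[
\|G(t_2,\cdot+y,\cdot+h)-G(t_1)\|\lesssim\frac{rR}\ell\lesssim RK\kappa\,M^{-1/2}\lesssim\eps .
\]
Together with \eqref{fG} and the definition of $\eps$, this proves \eqref{modulus}.
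\end{proof}

\subsection{Proof of Theorem \ref{cont}}
\begin{proof}
If $m$ is unbounded, then $M\to\infty$ as $r\to0$. So \eqref{modulus} gives $f\in C((0,T];L^1)$.

Fix $q\ge1$ and $0\le\varphi\in C_c^\infty(\Omega\times\R^3)$. Since $\beta_q$ is Lipschitz, $t\mapsto\int\beta_q(f)\varphi$ is continuous on $(0,T)$. By \eqref{ren} and Lemma \ref{upper}, its derivative is a bounded function plus the time marginal of $\varphi(\cR_3+\mu_q)$. This marginal therefore has no atom.

Continuity at $t=0$ is Lemma \ref{zero} for a constant sequence.
\end{proof}

\section{The cutoff approximation and the grazing collision limit}
\subsection{Proof of Theorem \ref{comp}}
\begin{proof}
Fix $t_0>0$ and $0<r<\min\{1,t_0/2\}$. Let $f^n_r$ be the convolution of $f^n$ with a smooth probability density supported in
\[
\{0\le t\le r,\ |x|\le r,\ |v|\le r\}.
\]
For fixed $r$, the first derivatives of $f^n_r$ are bounded in $L^\infty([t_0,T];L^1)$, and the second moments are bounded. By the Kolmogorov--Riesz and Arzel\`a--Ascoli theorems, $\{f^n_r\}_n$ is relatively compact in $C([t_0,T];L^1)$.

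Theorem \ref{main} and the assumption on $m_n$ give
\[
\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup_{t_0\le t\le T}\|f^n(t)-f^n_r(t)\|=0 .
\]
A diagonal argument along $r\to0$ and $t_0\to0$ yields a subsequence that satisfies \eqref{unif}. The limit is a uniform limit of continuous curves on each $[t_0,T]$, so it is continuous. The last assertion follows from Lemma \ref{zero}.
\end{proof}

\subsection{Proof of Theorem \ref{coul}}
\begin{proof}
We may assume that $f$ has positive mass. It suffices to show that every subsequence has a further subsequence satisfying \eqref{unif}. So we may assume that $f^n(s)\to f(s)$ in $L^1$ for almost every $s$. In particular the masses converge. By Theorem \ref{cont}, $f\in C((0,T];L^1)$.

Fix $t_*\in(0,T]$ and a small $\eps$. Choose $0\le G_*\in C_c^\infty$ with
\[
\int G_*<\int f,\qquad \|f(t_*)-G_*\|\le\eps/2 .
\]
Let $G(t,x,v)=G_*(x-(t-t_*)v,v)$, and let $L\ge1$ satisfy $|\nabla_v^jG|\le L^j$ for $j=1,2$ and $|t-t_*|\le1$. Take $0<\tau<\min\{t_*,\frac14\}$ so small that $k^2\tau L^2\le\eps$ and $\|f(t)-G(t)\|\le\eps$ for $|t-t_*|\le\tau$.

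Pick $s\in(t_*-\tau,t_*)$ which is regular for every $f^n$ and satisfies $f^n(s)\to f(s)$. For large $n$, Proposition \ref{stab} applies to $f^n$ and $G$. It gives
\[
\|f^n(t)-f(t)\|\lesssim\eps^{1/5}\qquad\text{for }s\le t\le\min\{t_*+\tau,T\}.
\]
This interval is a neighbourhood of $t_*$ in $(0,T]$. Finitely many such neighbourhoods cover $[t_0,T]$, and \eqref{unif} follows. Lemma \ref{zero} again treats $t_0=0$.
\end{proof}

\section{Toolbox: coercivity, velocity averages and the initial time}
\subsection{Coercivity}
We need the argument of \cite{ADVW} with a constant that is polynomial in $k$.

\begin{lem}\label{fourier}
Let $0\le g\le k$ be supported in $B_{2R}$, with $\int g\,dv\ge1/(2k)$. There is an absolute constant $C$ such that, for all $F\in L^2(\R^3)$,
\[
\int_{|\xi|\ge1}m(|\xi|)|\hat F(\xi)|^2d\xi\lesssim k^C\iiint b\,g_*(F'-F)^2\,d\sigma dv_*dv .
\]
\end{lem}

\begin{proof}
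Let $\xi^-=(\xi-|\xi|\sigma)/2$. It is proved in \cite{ADVW}, as a consequence of Bobylev's formula, that for $g\ge0$
\[
\iiint b\,g_*(F'-F)^2\,d\sigma dv_*dv\ge c\int|\hat F(\xi)|^2\int_{\Sp^2}b\Big(\frac\xi{|\xi|}\cdot\sigma\Big)\big(\hat g(0)-|\hat g(\xi^-)|\big)d\sigma d\xi,
\]
where $c>0$ is absolute. Here $|\xi^-|=|\xi|\sin(\theta/2)$, with $\theta$ the angle between $\xi$ and $\sigma$. So it is enough to show that
\[
\hat g(0)-|\hat g(\xi)|\gtrsim k^{-C}\min\{1,|\xi|^2\}.
\]
For a suitable phase $\vartheta$, the left-hand side equals $\int g(v)(1-\cos(\xi\cdot v+\vartheta))\,dv$. For $0<\alpha\le1$, the set
\[
\big\{v\in B_{2R}:\ \operatorname{dist}(\xi\cdot v+\vartheta,2\pi\mathbb Z)\le\alpha\min\{1,|\xi|\}\big\}
\]
lies in $\lesssim1+R|\xi|$ slabs of width $2\alpha\min\{1,1/|\xi|\}$. Its volume is thus $\lesssim\alpha R^3$. Take $\alpha=ck^{-2}R^{-3}$ with $c$ small. Then $g$ has mass at least $1/(4k)$ outside this set, and there $1-\cos(\xi\cdot v+\vartheta)\gtrsim\alpha^2\min\{1,|\xi|^2\}$.
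\end{proof}

\subsection{Velocity averages}
The next lemma is a form of the $L^2$ estimate of \cite{GLPS}.

\begin{lem}\label{average}
Let $w\in L^2(\R\times\Omega\times\R^3)$ and $\tau,\ell,\delta>0$. Put $\zeta=\eta_{\ell/2}-\eta_\ell$ and
\[
A(t,x,v)=\frac1\tau\int_0^\tau w(t-\varsigma,x-\varsigma v,v)\,d\varsigma .
\]
Then
\[
\|\zeta*_x\eta_\delta*_vA\|_{L^2}\lesssim\Big(\frac\ell{\tau\delta}\Big)^{1/2}\|w\|_{L^2}.
\]
\end{lem}

\begin{proof}
Take the Fourier transform in $(t,x)$, with dual variables $(\omega,\xi)$. Then $\hat A=N(\omega+\xi\cdot v)\hat w$, where $|N(y)|\le\min\{1,2/(\tau|y|)\}$. The Cauchy--Schwarz inequality gives
\[
|\eta_\delta*_v\hat A|^2\le(\eta_\delta*_v|N|^2)(\eta_\delta*_v|\hat w|^2).
\]
For $\xi\ne0$, integrating first in the directions orthogonal to $\xi$,
\[
\eta_\delta*_v|N|^2\lesssim\frac1\delta\int_\R|N(\omega+|\xi|y)|^2dy\lesssim\frac1{\tau\delta|\xi|}.
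\]
Since $\zeta$ has integral zero, $|\hat\zeta(\xi)|^2\lesssim\min\{1,\ell^2|\xi|^2\}\le\ell|\xi|$. Plancherel's theorem concludes the proof.
\end{proof}

\subsection{The initial time}
\begin{lem}\label{zero}
Let $f^n$ be renormalized solutions with the same $\gamma,\Lambda,H$, for any of the operators considered above, and assume \eqref{init}. Then
\[
\lim_{t_0\to0}\ \limsup_{n\to\infty}\ \sup_{0\le t\le t_0}\|f^n(t)-f_0\|=0 .
\]
\end{lem}

\begin{proof}
It suffices to show that $g_n=f^n(t_n)\to f_0$ in $L^1$ along any subsequence and for any $t_n\to0$.

Let $\varphi\in C_c^\infty$ and $\psi(t,x,v)=\varphi(x-tv,v)$. Use the cutoff $\chi$ with $t_1=0$. By \eqref{fw}, \eqref{ta}, \eqref{tb} and weak continuity in time,
\[
\Big|\int g_n\psi(t_n)-\int f^n(0)\varphi\Big|\le C_\varphi(\eps+k^2t_n).
\]
Letting $n\to\infty$ and then $\eps\to0$, and using \eqref{H}, we obtain $g_n\rightharpoonup f_0$ in $L^1$. By strict convexity and the Cauchy--Schwarz inequality,
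\[
\|g_n-f_0\|^2\lesssim\int\frac{(g_n-f_0)^2}{g_n+f_0}\lesssim\cH(g_n)+\cH(f_0)-2\cH\Big(\frac{g_n+f_0}2\Big).
\]
By \eqref{init}, $\limsup\cH(g_n)\le\cH(f_0)$. The entropy is weakly lower semicontinuous on sets with bounded mass and second moments. So the right-hand side tends to zero.
\end{proof}

\section{Conclusions and perspectives}
The bounds on mass, second moments and entropy alone give large solutions of the non-cutoff Boltzmann and Landau equations a modulus of continuity in $L^1$ at every positive time. The modulus is stable in the grazing limit. As a result the solutions are strongly continuous, and the cutoff and Landau approximations converge uniformly in time along subsequences.

These results fall short of a regularity theory for large data. The following questions remain.
\begin{enumerate}
\item We exclude atoms in time, but not a defect measure that is spread over time. Its removal, in particular for the Landau--Coulomb equation, is not proved here.
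\item The modulus is doubly logarithmic. One logarithm comes from the selection of the time scale, and the other from the $L\log L$ control of large values of $f$. We do not know whether either is necessary.
\item Uniqueness is not known in the class of Definition \ref{def}, so Theorem \ref{comp} gives neither a rate nor convergence of the full sequence.
\end{enumerate}

\end{document}
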